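\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newenvironment{proof}{\noindent{\bf Proof}:}{\vskip 5mm}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\zz}{{\bf Z}}
\newcommand{\ff}{{\bf F}}
\newcommand{\af}{{\bf A}^1}
\newcommand{\G}{{\bf G}}
\newcommand{\one}{{\bf 1}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\hd}{\hat{\Delta}}
\newcommand{\cone}{{\rm cone}}
\newcommand{\holim}{\operatorname{holim}}
\newcommand{\hocolim}{\operatorname{hocolim}}
\begin{document}
\begin{center}
{\Large\bf On the connectivity of thick spaces and the convergence of the slice tower}\\
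\vskip 4mm
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 4mm
\tableofcontents

\subsection{Introduction}
Voevodsky defined the slice filtration $\dots\to f_{q+1}E\to f_qE\to\dots\to E$ of a motivic spectrum in \cite{Open}, taking the tower of connective covers in topology as his model. His computation of the zero slice of the sphere \cite{Zero}, extended to perfect fields by Levine \cite{HC}, shows that the layers $s_qE$ are modules over $H_{\zz}$. For slices to serve as homotopy groups one also needs to recover $E$ from this tower. In topology that is possible because a highly connected spectrum receives no maps from a complex of small dimension. The definition of $f_q$ gives no such control. Indeed, smash powers of the multiplicative group move arbitrarily deep into the filtration while their connectivity stays zero.

We show here that this control does hold over a perfect field $k$ of finite transcendence degree over $\ff_p$. For every connective spectrum $E$, the sections of $f_qE$ over a smooth variety become arbitrarily highly connected as $q$ grows. The rate is explicit and does not depend on $E$. Hence every connective spectrum is the limit of its slice tower, and slices detect equivalences of connective spectra. No prime is inverted, no completion is taken and no finiteness is required of $E$. These properties characterize the fields of finite transcendence degree among the perfect fields of characteristic $p$ (Theorem \ref{main}). For infinite $k$ we also prove that every tower of connective slices is the slice tower of its limit (Theorem \ref{towers}), and we prove the corresponding convergence for all simply connected motivic spaces (Corollary \ref{unsttower}). In particular, a simply connected $q$-thick space in the sense of \cite{Zero} has connectivity at least of order $\log q$ on any given function field.

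Convergence for finite spectra is \cite[Conj. 13]{Open}. It fails over the real numbers, by an observation of Kriz. Levine \cite{Conv} proved it for finite spectra over perfect fields of finite cohomological dimension, with the characteristic inverted and with bounds depending on the spectrum. Bachmann, Elmanto and {\O}stv{\ae}r \cite{BEO} removed the finiteness assumption for spectra taken modulo an integer prime to the characteristic and modulo a power of $\rho$. Cellular spectra of finite type are treated in \cite{RSO}. None of these results applies to a general connective spectrum with rational coefficients. Cohomological dimension cannot govern that case: a construction of Ayoub \cite{Ayoub}, see also \cite{Bon}, gives a nonzero connective rational motive with no slices over any algebraically closed field of infinite transcendence degree.

The arithmetic input of our proof is that long Milnor--Witt symbols vanish in fields of bounded transcendence degree over $\ff_p$. This is a weak form of a conjecture of Bass and Tate \cite{BT}, and we give a complete proof in Section 2. We pass from symbols to all homotopy sheaves by an induction based on Levine's formula for the zero slice. The plan of combining a simplicial spectral sequence with generation by transfers of symbols comes from \cite{Conv}. A comparison lemma for fibrations then carries the result from spectra to spaces.

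We fall short of the expected picture in two respects. Our bounds are exponential in the transcendence degree, whereas Bass and Tate predict a linear bound for symbols. We also do not settle the case of non-real fields of characteristic zero and finite transcendence degree. The only obstacle there is the use of Chevalley's theorem in Section 2; see Remark \ref{charzero}.

\subsection{Symbols in fields of finite transcendence degree}
We use the notation of \cite[Ch. 3]{Morel} for the Milnor--Witt ring $K_*^{MW}(F)$. It is generated by $\eta$ and the symbols $[a]$, one has $K_*^{MW}/\eta=K_*^M$, and for $n\ge1$ the group $K_n^{MW}$ is generated by the products $[a_1]\cdots[a_n]$. Put $\langle a\rangle=1+\eta[a]$ and $\epsilon=-\langle-1\rangle$. Let $I(F)$ be the kernel of the rank on $K_0^{MW}(F)=GW(F)$.

\begin{theorem}\label{symbols}
Let $F$ be a field of transcendence degree at most $d$ over $\ff_p$. Then $I(F)^{d+2}=0$, and $K_n^{MW}(F)=0$ for $n>2\cdot3^d$.
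\end{theorem}

We may assume that $F$ is finitely generated. The next lemma uses the count of coefficients from the Tsen--Lang theorem \cite{Lang}. What matters is that the solution is found in the same finite set as the coefficients.

\begin{lemma}\label{torsion}
For $n>2\cdot 3^d$ the group $K_n^M(F)$ is torsion.
\end{lemma}
\begin{proof}
Choose generators $x_1,\dots,x_r$ of the field $F$. Let $V_m\subset F$ be the $\ff_p$-span of the monomials of degree $\le m$ in these generators and let $h(m)=\dim V_m$. For large $m$ the function $h$ is a polynomial of degree $\le d$, and therefore
\begin{equation}\label{count}
n\,h(m)>2\,h(3m).
\end{equation}
Let $A_m\subset K_n^M(F)$ be the subgroup generated by the symbols with entries in $V_m-\{0\}$. It is finitely generated, and $K_n^M(F)$ is the increasing union of the $A_m$. It suffices to show that $A_m=2A_m$ when (\ref{count}) holds, since $A_m$ is then finite.

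Let $a_1,\dots,a_n\in V_m-\{0\}$ and consider the equation
$$a_1g_1^2+\dots+a_ng_n^2=0,\qquad g_i\in V_m.$$
Its left side lies in $V_{3m}$, so it is a system of $h(3m)$ quadratic forms in $nh(m)$ variables over $\ff_p$. By (\ref{count}) and Chevalley's theorem it has a nonzero solution. Put $b_i=a_ig_i^2$ if $g_i\ne0$ and $b_i=a_i$ otherwise. A symbol whose entries add up to zero vanishes \cite[Lemma 1.3]{Milnor}. Applying this to the entries with $g_i\neq 0$ we get $\{b_1,\dots,b_n\}=0$. Expand this symbol by multilinearity. One term is $\{a_1,\dots,a_n\}$, and each of the others is an even multiple of a generator of $A_m$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{symbols}:}
Let $n>2\cdot 3^d$, so that $n-1>d+1$. For a prime $l\ne p$, the $l$-torsion of $K_n^M(F)=H^n(F,\zz(n))$ is a quotient of $H^{n-1}(F,\zz/l(n))$. By the theorem of Rost and Voevodsky \cite{BK} this group equals $H^{n-1}_{et}(F,\mu_l^{\otimes n})$, which is zero because $cd_l(F)\le d+1$. By Izhboldin's theorem \cite{Izh} there is no $p$-torsion. Lemma \ref{torsion} now gives $K_n^M(F)=0$.

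It follows that $K_n^{MW}(F)=\eta K_{n+1}^{MW}(F)$ for all $n>2\cdot3^d$. Hence for every $r$
$$K_n^{MW}(F)=\eta^rK_{n+r}^{MW}(F)\subset I(F)^rK_n^{MW}(F).$$
The field $F$ has the property $C_{d+1}$, so every $(d+2)$-fold bilinear Pfister form is isotropic and therefore metabolic. Since $I(F)$ embeds in the Witt ring we get $I(F)^{d+2}=0$, and both assertions follow.

\subsection{Contractions and the semi-local line}
From now on $k$ is a perfect field, and the letters $K,L$ denote finitely generated extensions of $k$. Presheaves on smooth $k$-schemes are extended to essentially smooth schemes by colimits. We write $\G$ for $\af-\{0\}$ pointed by $1$.

Let $M$ be a strictly $\af$-invariant sheaf and let $M_{-j}=\underline{Hom}(\G^{\wedge j},M)$ be its contractions. We use the following standard facts from \cite[Ch. 2--5]{Morel}. These sheaves are unramified. In particular, sections over a connected smooth scheme inject into the generic stalk. For $j\ge1$ they carry an action of $GW$ and multiplications $[u]:M_{-j-1}\to M_{-j}$ which satisfy the relations of $K_*^{MW}$.

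At a closed point $x$ of $\af_K=Spec\,K[t]$ take the monic minimal polynomial as the uniformizer $\pi_x$, and at infinity take $\pi_\infty=-1/t$. There are residue maps $\partial_x:M_{-j}(K(t))\to M_{-j-1}(K(x))$ with kernel $M_{-j}({\cal O}_x)$, and for $j\ge 0$ the sequence
\begin{equation}\label{milnor}
0\to M_{-j}(K)\to M_{-j}(K(t))\to\bigoplus_{x\in\af_K}M_{-j-1}(K(x))\to0
\end{equation}
is exact. For $j\ge1$ the residues are $GW(K)$-linear, and for $j\ge2$ one has
\begin{equation}\label{res}
\begin{array}{ll}
\partial_x([u]\xi)=\epsilon[u(x)]\,\partial_x\xi&\quad\mbox{for }u\in{\cal O}_x^*,\ \xi\in M_{-j}(K(t)),\\[2pt]
\partial_x([\pi_x]\xi)=\xi(x)&\quad\mbox{for }\xi\in M_{-j}({\cal O}_x).
\end{array}
\end{equation}

For $j\ge2$ define the transfer $\tau_x:M_{-j}(K(x))\to M_{-j}(K)$ as Bass--Tate and Morel do. Given $m$, choose $\beta\in M_{-j+1}(K(t))$ with residue $m$ at $x$ and no other residues on $\af_K$, and put $\tau_x(m)=-\partial_\infty\beta$. By (\ref{milnor}) and (\ref{res}) this is well defined, and
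\begin{equation}\label{tr}
\sum_{x\in\af_K}\tau_x\partial_x\beta=-\partial_\infty\beta,\qquad \tau_x([a]m)=[a]\tau_x(m)
\end{equation}
for all $\beta\in M_{-j+1}(K(t))$, $m\in M_{-j-1}(K(x))$ and $a\in K^*$.

If $P$ is a monic polynomial of degree $e$ then $[P]=[t^e]+[P/t^e]\langle t^e\rangle$, and $P/t^e$ takes the value $1$ at infinity. Hence
\begin{equation}\label{infty}
\partial_\infty([P]\xi)=\partial_\infty([t^e]\xi)\qquad\mbox{for all }\xi\in M_{-j}(K(t)),\ j\ge 2.
\end{equation}

\begin{lemma}\label{degree}
Let $j\ge2$, let $m\in M_{-j}(K)$ and let $x$ have degree $e$. Then $\tau_x(m|_{K(x)})=e_\epsilon m$, where $e_\epsilon=\sum_{r=0}^{e-1}\langle-1\rangle^r$. In particular $\tau_x$ is the identity for a rational point $x$.
\end{lemma}
\begin{proof}
Take $\beta=[\pi_x]m$. Apply (\ref{infty}) and the identities $[t^e]=e_\epsilon[t]$ and $[t]=[-1]-[\pi_\infty]$.
\end{proof}

Let $\hd^m_K$ be the semi-localization of the algebraic $m$-simplex over $K$ at its vertices. Thus $\hd^1_K$ is the semi-localization of $\af_K$ at $0$ and $1$. Put
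$$\overline{M}_{-j}(K)=M_{-j}(K)\big/\{\xi(1)-\xi(0)\ :\ \xi\in M_{-j}(\hd^1_K)\}.$$

\begin{lemma}\label{onestep}
Let $j\ge2$ and suppose that $\overline{M}_{-j}(K)=0$. Then $M_{-j}(K)$ is generated by the elements $\tau_x([u]m)$ with $u\in K(x)^*$ and $m\in M_{-j-1}(K(x))$.
\end{lemma}
\begin{proof}
For $\xi\in M_{-j}(\hd^1_K)$ consider $\beta=([t]-[t-1])\xi$. By (\ref{infty}) it has no residue at infinity. By (\ref{res}) its residues at $0$ and $1$ are $\xi(0)$ and $-\xi(1)$. So (\ref{tr}) and Lemma \ref{degree} give
$$\xi(1)-\xi(0)=\sum_{x\ne0,1}\tau_x\big(([t(x)]-[t(x)-1])\,\epsilon\,\partial_x\xi\big).$$
\end{proof}

\begin{proposition}\label{kill}
Let $N\ge1$. Suppose that for every finite extension $L$ of $K$ one has $K_N^{MW}(L)=0$ and $\overline{M}_{-j}(L)=0$ for $0\le j\le N+1$. Then $M(K)=0$.
\end{proposition}
\begin{proof}
We claim that for $0\le r\le N$ the group $M_{-2}(K)$ is generated by the elements
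$$\tau([u_1]\cdots[u_r]m),\qquad u_i\in L^*,\ m\in M_{-2-r}(L),$$
where $L$ is finite over $K$ and $\tau$ is a composition of transfers. This is clear for $r=0$. If $r<N$, Lemma \ref{onestep} writes $m$ as a sum of elements $\tau_x([u]m')$, and by (\ref{tr})
$$[u_1]\cdots[u_r]\,\tau_x([u]m')=\tau_x([u_1]\cdots[u_r][u]m').$$
This proves the claim, and the case $r=N$ gives $M_{-2}(K)=0$.

The hypotheses pass to finite extensions, so $M_{-2}(L)=0$ for all $L$ finite over $K$. By (\ref{milnor}) every section of $M_{-1}$ over $\hd^1_L$ is then constant. Hence $M_{-1}(L)=\overline{M}_{-1}(L)=0$ for all such $L$. The same argument now gives $M(K)=0$.
\end{proof}

\subsection{Thick spectra}
Let $SH_s$ be the motivic category of $S^1$-spectra over $k$ and $SH$ that of $T$-spectra. We regard them as $\infty$-categories when limits or modules are needed. An $S^1$-spectrum $E$ is $c$-connective if its homotopy sheaves $\upi_iE$ vanish for $i<c$, and connective if this holds with $c=0$. A $T$-spectrum $E$ is connective if all the $\Omega_T^\infty(E\wedge\G^{\wedge n})$ are. By Morel's theorems \cite{Conn}, \cite{Morel} the sheaves $\upi_iE$ are strictly $\af$-invariant, suspension spectra are connective, connectivities add under smash products, and $\upi_i\Omega_\G^jE=(\upi_iE)_{-j}$.

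\begin{definition}
An $S^1$-spectrum is $q$-thick if it is connective and belongs to the localizing subcategory $\Sigma_T^qSH_s$ generated by the objects $\G^{\wedge q}\wedge U_+$ with $U$ smooth. A $T$-spectrum is $q$-thick if it is connective and belongs to $\Sigma_T^qSH^{eff}$.
\end{definition}

By homotopy purity the suspension spectra of a $q$-thick space are $q$-thick; compare \cite[Prop. 3.6]{Zero}. The following lemma is well known.

\begin{lemma}\label{cover}
If $E$ is a connective $S^1$-spectrum or $T$-spectrum, then $f_qE$ is $q$-thick and $E/f_qE$ is connective.
\end{lemma}
\begin{proof}
Attach cones to $E$ along all maps from the objects $\Sigma_s^i\G^{\wedge q}\wedge U_+$ with $i\ge0$, and repeat this countably many times. We get a map $E\to E'$ with $E'$ connective and with $q$-thick fiber. The homotopy sheaves of $\Omega_\G^qE'$ (or of $\Omega^\infty_T\Omega_\G^qE'$) vanish in degrees $\ge0$ by construction and in negative degrees by connectivity. Thus $f_qE'=0$ and the fiber is $f_qE$.
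\end{proof}

In the rest of this section and in the next one, $k$ is infinite, perfect and of characteristic $p$.

\begin{theorem}\label{stable}
Let $E$ be a $q$-thick $S^1$-spectrum, let $K$ have transcendence degree at most $d$ over $\ff_p$, and let $i\ge0$. Then $\upi_iE(K)=0$ provided that $q\ge3^{d+3i+2}$.
\end{theorem}

\begin{example}\rm
For the suspension spectrum of $\G^{\wedge q}$ the group $\upi_0E(K)$ is $K_q^{MW}(K)$. So the vanishing of long symbols is necessary for any statement of this form.
\end{example}

We need three known results, all valid over any infinite perfect field.
\begin{enumerate}
\item[(A)] For $q\geq 1$ the functor $\Omega_\G$ maps $\Sigma_T^qSH_s$ into $\Sigma_T^{q-1}SH_s$, and $\Omega_T^\infty$ maps $\Sigma_T^qSH^{eff}$ into $\Sigma_T^qSH_s$. This is Levine's solution of Voevodsky's connectedness conjecture \cite[Sec. 7.4]{HC}; see also \cite[Sec. 2]{Conv}.
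\item[(B)] For $E$ in $SH_s$ one has $(s_0E)(L)\simeq|E(\hd_L^\bullet)|$. In particular this realization is contractible for $E$ in $\Sigma_TSH_s$. See \cite[Th. 7.1.1]{HC} and the proof of \cite[Lemma 4.3]{BF}.
\item[(C)] For $E$ in $SH_s$ the map $\pi_rE(\hd_L^m)\to\upi_rE(L(t_1,\dots,t_m))$ is injective. This is Gabber's injectivity theorem for semi-localizations of smooth varieties, applied to a homotopy invariant theory with Nisnevich excision \cite{CHK}.
\end{enumerate}
For connective $E$ it follows from (B) and (C) that there is a first quadrant spectral sequence
\begin{equation}\label{ss}
E^1_{m,r}=\pi_rE(\hd_L^m)\ \Rightarrow\ \pi_{m+r}(s_0E)(L).
\end{equation}

\noindent{\bf Proof of Theorem \ref{stable}:}
We use induction on $i$, for all $E$, $K$ and $d$ at once. Put $N=2\cdot3^d+1$ and $M=\upi_iE$. By Theorem \ref{symbols} and Proposition \ref{kill} it suffices to show that $\overline{M}_{-j}(L)=0$ for $L$ finite over $K$ and $0\le j\le N+1$.

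By (A) the spectrum $G=\Omega_\G^jE$ is $(q-j)$-thick, and
$$q-j\ \ge\ 3^{d+3i+2}-2\cdot3^d-2\ \ge\ 3^{d+3i+1}.$$
In particular $s_0G=0$, so the spectral sequence (\ref{ss}) for $G$ converges to zero. The group $\overline{M}_{-j}(L)$ is a quotient of $E^2_{0,i}$. No differential leaves this term. The differentials which enter it start from subquotients of
$$\pi_{i-m+1}G(\hd_L^m),\qquad 2\le m\le i+1.$$
For $i=0$ there are none. In general, (C) embeds such a group into the value of $\upi_{i-m+1}G$ on a field of transcendence degree at most $d+m$. We have $i-m+1<i$ and
$$(d+m)+3(i-m+1)+2=d+3i+5-2m\le d+3i+1,$$
so this value is zero by the inductive assumption. Hence $E^2_{0,i}=E^\infty_{0,i}=0$.

\subsection{Thick spaces}
By a space we mean here a pointed $\af$-local Nisnevich sheaf of spaces on smooth $k$-schemes. Its homotopy sheaves $\upi_iX$ are thus the $\af$-homotopy sheaves, and suspensions and cones are understood to be $\af$-localized.

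Write $L_qE=E/f_qE$ for $E$ in $SH_s$. The functor $L_q$ commutes with colimits, because its kernel is generated by compact objects. It preserves $c$-connective objects by Lemma \ref{cover}. Its kernel is a tensor ideal, so $L_q(E\wedge F)\simeq L_q(L_qE\wedge F)$. We call a map of spectra a {\em $q$-equivalence} if $L_q$ inverts it. A map of spaces is a $q$-equivalence if it becomes one on $S^1$-suspension spectra. For example, a map whose cone is $q$-thick, or becomes so after suspension, is a $q$-equivalence.

\begin{theorem}\label{unstable}
Let $X\to Y$ be a $q$-equivalence of simply connected spaces and let $K$ have transcendence degree at most $d$ over $\ff_p$. If $q\ge3^{d+3i+5}$ then $\upi_jX(K)\to\upi_jY(K)$ is an isomorphism for all $j\le i$. In particular $\upi_jY(K)=0$ in this range if $Y$ is simply connected and $q$-thick.
\end{theorem}

We first show that $q$-equivalences pass to homotopy fibers. The argument is modeled on the classical comparison theorem for the homology of fibrations.

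\begin{lemma}\label{nak}
Let $A$ be an augmented associative algebra in $SH_s$ whose augmentation ideal $\bar A$ is $1$-connective. Let $C$ be a connective right $A$-module such that $L_q(C\wedge_A\one)=0$. Then $L_qC=0$. The same holds for left modules.
\end{lemma}
\begin{proof}
The bar construction gives the cone of $C\to C\wedge_A\one$ an exhaustive increasing filtration with quotients $\Sigma_s^rC\wedge\bar A^{\wedge r}$, $r\ge1$. Suppose that $L_qC$ is $c$-connective. Then $L_q$ takes each of these quotients, and hence the cone, to a $(c+2)$-connective spectrum. By assumption $L_q$ takes the cone to $\Sigma_sL_qC$, so $L_qC$ is $(c+1)$-connective. Starting from $c=0$ we find that all the homotopy sheaves of $L_qC$ vanish.
\end{proof}

\begin{lemma}\label{compare}
Consider a map from a fiber sequence $F\to X\to B$ to a fiber sequence $F'\to X'\to B'$, with $B$ and $B'$ simply connected. If $X\to X'$ and $B\to B'$ are $q$-equivalences then so is $F\to F'$.
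\end{lemma}
\begin{proof}
Put $A=\Sigma_s^\infty(\Omega B)_+$ and $P=\Sigma_s^\infty F_+$, and define $A'$, $P'$ in the same way. Since $\Omega B$ and $\Omega B'$ are connected, Lemma \ref{nak} applies to $A$ and $A'$. As a Nisnevich sheaf, $X$ is the homotopy quotient of $F$ by $\Omega B$. The functor $\Sigma_s^\infty(-)_+$ is monoidal and preserves colimits, so
$$P\wedge_A\one\simeq\Sigma_s^\infty X_+,\qquad \one\wedge_A\one\simeq\Sigma_s^\infty B_+,$$
and likewise for the second sequence.

The functor $-\wedge_{A'}\one$ takes the map $\one\wedge_AA'\to\one$ to $\Sigma_s^\infty B_+\to\Sigma_s^\infty B'_+$. Lemma \ref{nak}, applied to the cone, shows that $\one\wedge_AA'\to\one$ is a $q$-equivalence. Then so is its section $\one\wedge_AA\to\one\wedge_AA'$, and by the same lemma so is $A\to A'$.

Comparing bar constructions term by term, we see that $P'\wedge_A\one\to P'\wedge_{A'}\one$ is a $q$-equivalence. Its composition with $P\wedge_A\one\to P'\wedge_A\one$ is induced by $X\to X'$. Thus $P\wedge_A\one\to P'\wedge_A\one$ is a $q$-equivalence, and Lemma \ref{nak} shows that $P\to P'$ is one too.
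\end{proof}

\noindent{\bf Proof of Theorem \ref{unstable}:}
Let $QX=\Omega_s^\infty\Sigma_s^\infty X=\hocolim_r\Omega^r\Sigma_s^rX$, and let $RX$ be the fiber of $X\to QX$. Suppose that $X$ is $(c-1)$-connected with $c\ge2$. Morel's connectivity and simplicial suspension theorems \cite[Ch. 6]{Morel} say that $\Sigma_s^rX$ is $(c+r-1)$-connected, and that $\upi_jX\to\upi_jQX$ is an isomorphism for $j\le2c-2$ and an epimorphism for $j=2c-1$. Therefore $RX$ is $c$-connected.

Lemma \ref{compare}, applied repeatedly to path fibrations, shows that each map $\Omega^r\Sigma_s^rX\to\Omega^r\Sigma_s^rY$ is a $q$-equivalence. Hence $QX\to QY$ is a $q$-equivalence, and by the same lemma so is $RX\to RY$.

Fix $i$ and argue by descending induction on a common lower bound for the connectivities of $X$ and $Y$. If both are $i$-connected there is nothing to prove. So we may assume that $\upi_jRX(K)\to\upi_jRY(K)$ is an isomorphism for $j\le i$. The cone of $\Sigma_s^\infty X\to\Sigma_s^\infty Y$ is $q$-thick, and by Theorem \ref{stable} its homotopy groups on $K$ vanish in degrees $\le i+1$. Thus $\upi_jQX(K)\to\upi_jQY(K)$ is bijective for $j\le i$ and surjective for $j=i+1$. The five lemma completes the proof.
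\vskip 5mm

Let $P_q$ be the localization of the category of spaces with respect to the maps $\Sigma_s^2\G^{\wedge q}\wedge U_+\to pt$, for $U$ smooth. Nullification functors of this kind are studied in \cite{ABH}. They form a tower $\dots\to P_{q+1}X\to P_qX\to\dots$, which is an unstable form of the tower $E/f_qE$.

\begin{cor}\label{unsttower}
Suppose that $k$ has finite transcendence degree over $\ff_p$. Let $X$ be a simply connected space and $U$ a smooth variety. Then the connectivity of the map $X(U)\to(P_qX)(U)$ tends to infinity with $q$, uniformly in $X$. In particular $X\simeq\holim_qP_qX$.
\end{cor}
\begin{proof}
The space $P_qX$ is built from $X$ by attaching cones over simply connected $q$-thick spaces. So it is simply connected and $X\to P_qX$ is a $q$-equivalence. Fix $i$. For $2\le j\le i$ the kernel and cokernel of $\upi_jX\to\upi_jP_qX$ are strictly $\af$-invariant, hence unramified. By Theorem \ref{unstable} they vanish on the generic points of all schemes \'etale over $U$, once $q$ exceeds a bound depending only on $i$, $\dim U$ and $k$. They then vanish on the small Nisnevich site of $U$. This site has homotopy dimension at most $\dim U$, so the map on sections is $(i-\dim U)$-connected.
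\end{proof}

\subsection{Convergence of the slice tower}
In this section $k$ is any perfect field of characteristic $p$, possibly finite, and spectra are $T$-spectra. For a smooth variety $U$ put
$$E_{i,n}(U)=Hom_{SH}(\Sigma_s^i\Sigma_T^\infty U_+,\,E\wedge\G^{\wedge n}).$$
Following \cite{Open}, we call $E$ convergent if for every $r$ the images of the $f_qE$, $q\ge r$, define a separated filtration on each group $(f_rE)_{i,n}(U)$.

\begin{theorem}\label{main}
The following conditions are equivalent:
\begin{enumerate}
\item $k$ has finite transcendence degree over $\ff_p$;
\item for all $U,i,n$ there is a $q_0$ such that $(f_qE)_{i,n}(U)=0$ for all $q\ge q_0$ and all connective $E$;
\item for every connective $E$ the map $E\to\holim_qE/f_qE$ is an equivalence;
\item every connective $E$ is convergent;
\item a connective spectrum all of whose slices vanish is zero.
\end{enumerate}
\end{theorem}

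The implication from (1) to (2) has the following explicit form.

\begin{proposition}\label{explicit}
Let $k$ have transcendence degree $d_0<\infty$ over $\ff_p$, let $U$ be smooth of dimension $e$ and let $E$ be $q$-thick. Then $E_{i,n}(U)=0$ provided that $q+n\ge3^{d_0+4e+3i+2}$.
\end{proposition}
\begin{proof}
We first show that for $j\ge0$ and $K$ of transcendence degree at most $d$ over $\ff_p$,
\begin{equation}\label{fields}
E_{j,n}(K)=0\qquad\mbox{if }q+n\ge3^{d+3j+2}.
\end{equation}
If $k$ is infinite, $\Omega_T^\infty(E\wedge\G^{\wedge n})$ is $(q+n)$-thick by (A), and (\ref{fields}) is Theorem \ref{stable}.

Let $k$ be finite and let $\alpha\in E_{j,n}(K)$. For a prime $l$ let $k_l$ be the $\zz_l$-extension of $k$. Base change to $k_l$ preserves $q$-thick spectra and is compatible with sections over fields. So $\alpha$ vanishes over the compositum $Kk_l$, and hence over a finite separable extension of $K$ whose degree is a power of $l$. The group $E_{j,n}(K)$ is $M_{-2}(K)$ for $M=\upi_j\Omega_T^\infty(E\wedge\G^{\wedge(n+2)})$. By Lemma \ref{degree}, $\alpha$ is therefore killed by an element of $GW(K)$ whose rank is a power of $l$. Using two different primes we see that it is killed by an element of rank one. Such an element is invertible because $I(K)$ is nilpotent. This proves (\ref{fields}).

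Now take $d=d_0+e$. Homotopy sheaves are unramified, so (\ref{fields}) and the connectivity of $E$ show that the sheaves $\upi_j\Omega_T^\infty(E\wedge\G^{\wedge n})$ with $j\le i+e$ vanish on the small Nisnevich site of $U$. This site has cohomological dimension at most $e$, and the descent spectral sequence gives $E_{i,n}(U)=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}
Lemma \ref{cover} and Proposition \ref{explicit} show that (1) implies (2). Condition (2) clearly implies (4). By the Milnor exact sequence it gives $\holim_qf_qE=0$, which is (3).

If all the slices of $E$ vanish then all the maps $f_{q+1}E\to f_qE$ are equivalences. Since $E=\hocolim_{q\to-\infty}f_qE$ we get $f_qE\simeq E$ for every $q$. Hence each of (3) and (4) implies (5).

To see that (5) implies (1) we use Ayoub's construction. Suppose that $k$ contains algebraically independent elements $t_1,t_2,\dots$ and put
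$$E=\hocolim\big(\one\xrightarrow{[t_1]}\G\xrightarrow{[t_2]}\G^{\wedge2}\xrightarrow{[t_3]}\cdots\big).$$
This spectrum is $q$-thick for every $q$, so it is connective and its slices vanish. If $E$ were zero, compactness of $\one$ would give $[t_1]\cdots[t_n]=0$ for some $n$, and hence $\{t_1,\dots,t_n\}=0$ in $K_n^M(k)$. Iterated residues show that this symbol has infinite order over $\ff_p(t_1,\dots,t_n)$. Milnor $K$-theory is injective on purely transcendental extensions and has torsion kernel on algebraic ones. So the symbol has infinite order over $k$ as well, and $E\ne0$.
\vskip 5mm

Theorem \ref{main} says that a connective spectrum is determined by its slice tower. Conversely, all possible towers occur.

\begin{theorem}\label{towers}
Let $k$ be infinite and of finite transcendence degree over $\ff_p$. Let $\dots\to E_2\to E_1\to E_0=0$ be a tower of spectra such that, for every $r$, one has $f_rE_r=0$ and the fiber of $E_{r+1}\to E_r$ is $r$-thick. Then $E=\holim_rE_r$ is connective and effective, and $E/f_qE\simeq E_q$ for all $q\ge0$.
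\end{theorem}
\begin{proof}
Let $G_q$ be the fiber of $E\to E_q$. Since $f_qE_q=0$ and $G_0=E$, it suffices to show that $G_q$ is $q$-thick. For $r\ge q$ the fiber $G_{q,r}$ of $E_r\to E_q$ is $q$-thick, and there is a triangle
\begin{equation}\label{tri}
G_r\to G_q\to G_{q,r}.
\end{equation}
Each $G_r$ is the homotopy limit of a tower of $r$-thick spectra. Fix $e,i,n$. By Proposition \ref{explicit} and the Milnor exact sequence, for all large $r$ one has $(G_r)_{j,n}(U)=0$ whenever $j\le i$ and $\dim U\le e$. The same vanishing then holds for localizations of such $U$. Evaluating (\ref{tri}) on fields we conclude that every $G_q$ is connective.

We now use the criterion of Bachmann and Fasel \cite[Th. 4.4]{BF}, which follows from Levine's results recalled above. It says that a spectrum $G$ lies in $\Sigma_T^qSH^{eff}$ if and only if
$$\Phi(G)=|\Omega_T^\infty(G\wedge\G^{\wedge n})(\hd_K^\bullet)|$$
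is contractible for all $K$ and all $n>-q$. Fix such $K$ and $n$. Then $\Phi(G_{q,r})=0$, so (\ref{tri}) gives $\Phi(G_q)\simeq\Phi(G_r)$ for all $r\ge q$. By (\ref{ss}) and the vanishing just proved, the connectivity of $\Phi(G_r)$ tends to infinity with $r$. Hence $\Phi(G_q)=0$.
\end{proof}

\begin{remark}\rm
After a shift, conditions (3)--(5) of Theorem \ref{main} apply to all spectra which are bounded below. That hypothesis cannot be dropped. If $k$ contains a primitive $l$-th root of unity, the spectrum obtained from $H_{\zz/l}$ by inverting the Bott element is nonzero and has no slices.
\end{remark}

\begin{remark}\label{charzero}\rm
In characteristic zero, condition (5) again fails in infinite transcendence degree. It also fails over formally real fields, as one sees by taking $t_i=-1$ in the construction above. For the remaining fields the question is left open. Sections 3--6 use the characteristic only through Theorem \ref{symbols}. Their conclusions therefore hold, with other bounds, over any non-real field $k$ of characteristic zero such that for each $e$ some $K_N^{MW}$ vanishes on all extensions of $k$ of transcendence degree at most $e$. The conjecture of Bass and Tate predicts this whenever $k$ is non-real and of finite transcendence degree over ${\bf Q}$.
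\end{remark}

\end{document}
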